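\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\allowdisplaybreaks

\title[Strong solutions of the Volterra $\alpha$-root process]
{Strong solutions of the Volterra $\alpha$-root process and of the rough Heston model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the affine two-factor model based on the $\alpha$-root process,
$\alpha\in(1,2]$, with a memory kernel $t^{\beta-1}$ in the first factor. We prove
that it has a strong solution, and that pathwise uniqueness holds, if and only if
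$\beta\ge\alpha-1$. In particular, for every Hurst index $H\in(0,1/2)$ the rough
Heston model has no strong solution, and pathwise uniqueness fails for it.
\end{abstract}

\maketitle

\section{Introduction}

Let $(Y,X)$ be the two-dimensional process given by
\begin{equation}\label{model}
\begin{cases}
\displaystyle Y_t=y_0+\int_0^t\frac{(t-s)^{\beta-1}}{\Gamma(\beta)}
 \Big((a-bY_s)\,\dd s+\sigma Y_s^{1/\alpha}\,\dd L_s\Big),\qquad Y_t\ge0,\\[3mm]
\displaystyle X_t=x_0+\int_0^t(m-\theta X_s)\,\dd s+\int_0^t\sqrt{Y_s}\,\dd B_s,
\end{cases}
\end{equation}
with parameters
\begin{equation}\label{param}
\alpha\in(1,2],\quad 1-\tfrac1\alpha<\beta\le1,\quad y_0,\sigma>0,\quad a,b\ge0,\quad
x_0,m,\theta\in\mathbb R .
\end{equation}
Here $L$ is a spectrally positive $\alpha$-stable L\'evy process, which for $\alpha=2$
is a standard Brownian motion, and $B$ is a Brownian motion independent of $L$. The
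lower bound on $\beta$ says that the kernel is in $L^\alpha$ near zero. We call $Y$ the
Volterra $\alpha$-root process.

For $\beta=1$, \eqref{model} is the affine two-factor model of Barczy \textit{et al.}\
\cite{BDLP}, whose exponential ergodicity for $\alpha<2$ was proved by Jin, Kremer and
R\"udiger \cite{JKR}. Both papers start from the fact that the equation has a unique
strong solution \cite{FL,YW}. This fact has since been extended to affine Markov
processes on $\mathbb R_{\ge0}^k\times\mathbb R^n$ \cite{FJR}. For $\beta<1$ the Markov
property is lost, but the Laplace transform remains exponential-affine. When $\alpha=2$
and $\beta=H+1/2<1$, the process $Y$ is the variance in the rough Heston model of El
Euch and Rosenbaum \cite{ER}. The general theory of affine Volterra processes is due to
Abi Jaber, Larsson and Pulido \cite{ALP}. Square-integrable jumps were added in
\cite{AJ,BLP}, and the long-time behaviour was studied by Friesen and Jin \cite{FJ}.

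A basic question about such a model is whether the process is determined by the noise
that drives it. Without this property no simulation scheme built from the noise can
converge in probability, and the common noise does not single out a coupling of two
solutions.

For $\alpha=2$, weak existence and uniqueness in law are known \cite{ALP,MS}. Pathwise
uniqueness is known for regular bounded kernels, see Pr\"omel and Scheffels \cite{PS}
and, for equations with stable jumps, Alfonsi and Szulda \cite{AS}. For the singular
kernel in \eqref{model} and Brownian noise, Mytnik and Salisbury \cite{MS} proved it
when the noise coefficient is H\"older continuous of order larger than $1/(2\beta)$.
This misses the square root for every $\beta<1$. To our knowledge, strong existence and
pathwise uniqueness for \eqref{model} have remained open for all $\beta<1$, and in
particular for the rough Heston model.

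Our main result, Theorem \ref{main} below, settles the question in the whole range
\eqref{param}:
\[
\text{strong existence}\iff\text{pathwise uniqueness}\iff\beta\ge\alpha-1 .
\]
Thus the rough Heston model has no strong solution, whatever its parameters and however
short the time interval. Not even the integrated variance or the price at a single time
is a function of the driving Brownian motions (Corollary \ref{cor}). For $\alpha<2$,
strong solvability survives a certain amount of roughness, including the critical value
$\beta=\alpha-1$. The negative part holds for general completely monotone kernels
(Theorem \ref{nostrong}).

The proof compares the solution with an approximation in which the immigration arrives
in small lumps at deterministic times. Each lump starts a cluster. A martingale argument
shows that a cluster of initial mass $\varepsilon$ survives for a time $s$ with
probability at most $C\varepsilon s^{-r}$, for any $r>\beta/(\alpha-1)$. If
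$\beta<\alpha-1$, this bound is integrable at $s=0$, and moreover the solution spends a
positive amount of time at zero. A solution driven by the same noise, but with diffuse
immigration, is then unable to follow the surviving clusters. This contradicts the
existence of a strong solution. If $\alpha-1\le\beta<1$, we show instead that $Y_t$ has
negative moments of all orders, and pathwise uniqueness follows by linearization.

The idea of separating two solutions by clusters born from small immigrants is due to
Burdzy, Mueller and Perkins \cite{BMP}. Chen \cite{Chen} used it to disprove pathwise
uniqueness for the equation of super-Brownian motion with immigration. Our conclusion is
analogous to Chitashvili's theorem on sticky Brownian motion \cite{Chi,War}. The
Riccati--Volterra equation and the use of the resolvent of the first kind come from
\cite{ALP,ER}. For the atom of $Y_t$ at zero when $\alpha=2$, see also \cite{FGW}; we
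need a quantitative form and prove it directly.

Section 2 collects notation and standard facts. In Section 3 we compute the Laplace
transform of $Y$ and deduce uniqueness in law. Section 4 treats the convergence and
existence of weak solutions, and Section 5 the behaviour of $Y$ near zero. In Section 6
we show that strong solutions do not exist in the rough regime. Section 7 contains the
main theorem. Three technical estimates are proved in the appendix.

\section{Preliminaries}

We fix $T>0$ and work on $[0,T]$. We write $\|\cdot\|_q$ for the norm of
$L^q=L^q[0,T]$, and $\mathbb D$ for the Skorokhod space. We put
\[
(k*f)(t)=\int_0^tk(t-s)f(s)\,\dd s,\qquad (k*\dd Z)(t)=\int_{[0,t]}k(t-s)\,\dd Z_s .
\]
A finite measure $A$ on $[0,T]$ is identified with the function $A_t=A([0,t])$.
Positive constants $c,C$ may change from line to line. All filtrations satisfy the usual
conditions, and L\'evy processes are L\'evy with respect to the given filtration
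$(\F_t)$. For $y\in L^1$, let $\Lambda_jy$ be the step function whose value on each
dyadic subinterval of length $2^{-j}T$ is the mean of $y$ over the preceding one, and is
$0$ on the first. The maps $\Lambda_j$ are contractions of $L^1$ that converge strongly
to the identity.

We normalize $L$ by $\E e^{-\lambda L_t}=e^{t\lambda^\alpha/\alpha}$, $\lambda\ge0$. For
$\alpha<2$ its L\'evy measure is
$\nu(\dd z)=(\alpha\Gamma(-\alpha))^{-1}z^{-1-\alpha}\one_{\{z>0\}}\dd z$. Let $H$ be
predictable with $\|H\|_\alpha<\infty$ a.s. We use three standard facts.
\begin{enumerate}
\item[(L1)] The integral $\int H\,\dd L$ is a local martingale, and
$\E\sup_t|\int_0^tH\,\dd L|^q\le C\,\E\|H\|_\alpha^q$ for $0<q<\alpha$. For $\alpha<2$
see \cite[Remark A.8]{LM}.
\item[(L2)] If $H\ge0$, then $\exp(-\int H\,\dd L-\frac1\alpha\int H^\alpha\dd s)$ is a
local martingale.
\item[(L3)] If $L^0,\dots,L^n$ are independent copies of $L$ and the predictable
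processes $w_k\ge0$ satisfy $\sum_k w_k^\alpha=1$, then $\sum_k\int w_k\,\dd L^k$ is a
L\'evy process with the law of $L$. Indeed, it has the same deterministic
characteristics \cite[Section II.4]{JS}.
\end{enumerate}
If $Y\ge0$ is predictable and $M=\int Y^{1/\alpha}\dd L$, then (L1) and Jensen's
inequality give
\begin{equation}\label{conv}
\E\|k*\dd M\|_1\le C\|k\|_\alpha\,(\E\|Y\|_1)^{1/\alpha},\qquad k\in L^\alpha .
\end{equation}
The same bound holds for a kernel $k(t,s)$ dominated in modulus by $|k(t-s)|$. By
density of smooth kernels and localization, $k*\dd M$ is a random element of $L^1$
whenever $\|Y\|_1<\infty$ a.s., and $h*(k*\dd M)=(h*k)*\dd M$ for $h\in L^1$. For
bounded $h$ this identity holds a.s.\ at each fixed time. In Section 7 we shall need a
sharper bound.

\begin{lem}\label{Lq}
If $\alpha<q\le2$, then $\E\|k*(H\,\dd L)\|_q\le C\|k\|_q\,\E\|H\|_\alpha$ for all
$k\in L^q$ and all predictable $H$.
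\end{lem}
\begin{proof} See the appendix. \end{proof}

Until the end of Section 6, $K$ is a completely monotone function on $(0,\infty)$ with
$K(0+)=\infty$ and $K\in L^\alpha$. By \cite[Chapter 5, Theorems 3.1 and 5.4]{GLS} it
has the following properties.
\begin{enumerate}
\item[(K1)] For $\kappa\ge0$, the solution $K_\kappa$ of $K_\kappa+\kappa K*K_\kappa=K$
is completely monotone, and $\kappa\int_0^\infty K_\kappa\le1$.
\item[(K2)] There is a locally integrable, completely monotone function $R$ with
$K*R=1$. We put $\Pi=-R'\ge0$.
\end{enumerate}
For a finite measure $A$, called the \emph{input}, we consider the equation
\begin{equation}\label{eq}
Y=K*\dd Z,\qquad Z=A+M,\qquad M=\int_0^\cdot Y_s^{1/\alpha}\,\dd L_s .
\end{equation}
A \emph{solution} is a pair $(Y,L)$ on some filtered probability space such that $Y\ge0$
is predictable, $\|Y\|_1<\infty$ a.s., and \eqref{eq} holds
$\dd t\otimes\PP$-almost everywhere. Solutions of \eqref{model} are understood in the
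same way. We regard $Y$ as a random element of $L^1$ and write $S_t=\int_0^tY_s\,\dd s$.
A predictable version of $Y$ is recovered from $S$ by taking left derivatives.

\emph{Pathwise uniqueness} means that two solutions with the same filtration and the
same $L$ coincide. A solution is \emph{strong} if $Y=\Phi(L)$ a.s.\ for a measurable map
$\Phi:\mathbb D\to L^1$. Since the increments of $L$ after time $t$ are independent of
$\F_t$, the process $S$ is then adapted to the completed filtration of $L$. So this is
the usual notion, and $\Phi$ yields a solution when applied to any L\'evy process with
the law of $L$.

For $\beta<1$ the first equation in \eqref{model} is of the form \eqref{eq}. To see
this, let $K^0(t)=t^{\beta-1}/\Gamma(\beta)$ and $R^0(t)=t^{-\beta}/\Gamma(1-\beta)$, so
that $K^0*R^0=1$. The equation reads
$Y+bK^0*Y=K^0*(y_0R^0+a)+\sigma K^0*\dd M$. By (K1) this is equivalent to \eqref{eq}
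with
\begin{equation}\label{red}
K=\sigma K^0_b,\qquad R=\sigma^{-1}(R^0+b),\qquad
A(\dd t)=\sigma^{-1}\big(y_0R^0(t)+a\big)\dd t .
\end{equation}
Since $K^0-bK^0*K^0\le K_b^0\le K^0$ and $K^0_b$ is positive and nonincreasing, we have
in this case
\begin{equation}\label{frac}
ct^{\beta-1}\le K(t)\le Ct^{\beta-1},\quad \Pi(t)\ge ct^{-1-\beta},\quad
A(\dd t)\ge ct^{-\beta}\dd t\quad\text{on }(0,T].
\end{equation}

\begin{lem}\label{mass}
Equation \eqref{eq} is equivalent to $S=K*Z$. Every solution satisfies $R*Y=Z$ a.e.\ and
$Z\ge0$, and $M$ is a martingale. For $q<\alpha$, the moment $\E\|Y\|_1^q$ is bounded by
a constant depending only on $\alpha$, $q$, $\|K\|_1$ and $A_T$.
\end{lem}
\begin{proof}
The first claim follows from $1*(K*\dd Z)=K*Z$. Convolving with $R$ gives
$1*(R*Y)=1*Z$. Hence $Z=R*Y\ge0$ a.e., and $Z\ge0$ by right-continuity. The local
martingale $M$ is therefore bounded below, so $\E Z_t\le A_t$ and
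$\E\|Y\|_1\le\|K\|_1A_T$. The remaining claims follow from (L1) and
$\|Y\|_1\le\|K\|_1\sup_tZ_t$.
\end{proof}

We think of $Z_t$ as the total mass of a population, and of $A$ as immigration.

\section{Laplace transform of the process $Y$}

The Laplace transform is governed by the Riccati--Volterra equation
\begin{equation}\label{ric}
\psi=K*\big(f-\psi^\alpha/\alpha\big).
\end{equation}

\begin{lem}\label{riclem}
For each bounded measurable $f\ge0$, equation \eqref{ric} has a unique bounded solution
$\psi_f\ge0$. If $\psi_1,\psi_2\ge0$ are bounded solutions for integrable functions
$f_1\le f_2$, then $\psi_1\le\psi_2$ a.e.
\end{lem}
\begin{proof}
For every $\kappa>0$, \eqref{ric} is equivalent to
$\psi=K_\kappa*(f+\kappa\psi-\psi^\alpha/\alpha)$. Let $D>0$ satisfy
$D^\alpha\ge\alpha\sup f$, and take $\kappa\ge D^{\alpha-1}$. By (K1), the right-hand
side is then an increasing map of the set of $[0,D]$-valued functions into itself.
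Monotone iteration from $0$ gives a solution.

For the comparison, take $\kappa\ge\sup(\psi_1\vee\psi_2)^{\alpha-1}$. The difference
$\delta=\psi_2-\psi_1$ satisfies $\delta=K_\kappa*(f_2-f_1+h\delta)$ with
$0\le h\le\kappa$. Hence $\delta^-\le\kappa K_\kappa*\delta^-$. Since
$\kappa\|K_\kappa\|_1<1$, we get $\delta^-=0$. Uniqueness follows as well.
\end{proof}

\begin{prop}\label{laplace}
Every solution of \eqref{eq} satisfies, for $t\le T$ and bounded $f\ge0$,
\begin{equation}\label{lap}
\E\exp\{-(f*Y)(t)\}=\exp\{-(\psi_f*\dd A)(t)\}.
\end{equation}
\end{prop}
\begin{proof}
Write $\psi=\psi_f$. Associativity gives
$((f-\psi^\alpha/\alpha)*Y)(t)=(\psi*\dd Z)(t)$, that is,
\begin{equation}\label{lap2}
\exp\{-(f*Y)(t)\}=\exp\{-(\psi*\dd A)(t)\}\,\mathcal E_t ,
\end{equation}
where
\[
\mathcal E_v=\exp\Big\{-\int_0^v\psi(t-s)\,\dd M_s
-\frac1\alpha\int_0^v\psi(t-s)^\alpha Y_s\,\dd s\Big\},\qquad v\le t .
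\]
By (L2), $\mathcal E$ is a local martingale. It remains to show that
$\E\mathcal E_t=1$.

Put $Z'=A_T+M\ge Z\ge0$. The bracket $[\mathcal E,M]$ is nonincreasing, because
$\psi\ge0$ and $M$ has no negative jumps. So the nonnegative process $\mathcal EZ'$ is a
supermartingale. Let $\tau_n=\inf\{v:Z'_v>n\}$. Up to time $\tau_n$ we have
$S=K*Z\le n\|K\|_1$. Hence (L2), applied with $2\psi$ in place of $\psi$, shows that
$\mathcal E$ stopped at $\tau_n$ is bounded in $L^2$. Therefore
\[
1=\E\mathcal E_{t\wedge\tau_n}\le\E\mathcal E_t+\E[\mathcal E_{\tau_n};\tau_n\le t]
\le\E\mathcal E_t+A_T/n .
\]
Let $n\to\infty$. The inequality $\E\mathcal E_t\le1$ holds by Fatou's lemma.
\end{proof}

To pass from the law of $Y$ to that of $(Y,L)$ we use an idea of Cherny \cite{Cherny}.

\begin{prop}\label{joint}
All solutions $(Y,L)$ of \eqref{eq} have the same law on $L^1\times\mathbb D$. If $B$ is
a Brownian motion such that $(L,B)$ is an $(\F_t)$-L\'evy process with independent
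components, then $B$ is independent of $(Y,L)$.
\end{prop}
\begin{proof}
Enlarge the space by an independent copy $\hat L$ of $L$, and by an independent Brownian
motion $B$ if none is given. Put
\[
L'=\int\one_{\{Y=0\}}\dd L+\int\one_{\{Y>0\}}\dd\hat L .
\]
As in (L3), $(L',B)$ is a L\'evy process with the law of $(L,B)$, and
$[M,L']=[M,B]=0$. For real step functions $h_1,h_2$, let $\mathcal E'$ be the process
$\exp(i\int h_1\dd L'+i\int h_2\dd B)$ divided by its expectation. It is a bounded
martingale, and $[\mathcal E,\mathcal E']=0$, where $\mathcal E$ is the martingale in
\eqref{lap2} with $t=T$. Thus $\E[\mathcal E_T\mathcal E'_T]=1$. By \eqref{lap2}, $Y$ is
independent of $(L',B)$, and its law is determined by \eqref{lap}.

Finally, $M=R*Y-A$ a.e., and
\[
L=\lim_{\eta\downarrow0}\int\one_{\{Y>\eta\}}Y^{-1/\alpha}\dd M
+\int\one_{\{Y=0\}}\dd L'
\]
in probability. Replacing the bounded integrands by their images under $\Lambda_j$, we
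see that $L$ is an iterated limit in probability of fixed measurable functions of
$(Y,L')$. Both assertions follow.
\end{proof}

\section{Convergence and existence of weak solutions}

\begin{prop}\label{limit}
Let $A^n\to A$ weakly. For each $n$, let $L^n$ be a L\'evy process with the law of $L$,
let $Y^n\ge0$ be predictable, and put $M^n=\int(Y^n)^{1/\alpha}\dd L^n$. Suppose that
$\sup_n\E\|Y^n\|_1<\infty$ and
\[
\|Y^n-K*\dd A^n-K*\dd M^n\|_1\to0\quad\text{in probability}.
\]
Then \eqref{eq} has a solution $(Y,L)$, and $(Y^n,L^n)$ converges to it in law on
$L^1\times\mathbb D$.
\end{prop}
\begin{proof}
\emph{Step 1: tightness.} Let $k$ be smooth and vanish near $0$. Then
$k*\dd A^n\to k*\dd A$ in $L^1$. By (L1), the functions $k*\dd M^n=k'*M^n$ are bounded
in probability in the Lipschitz norm, so they are tight in $L^1$. Now approximate $K$ in
$L^\alpha$ by such $k$ and use \eqref{conv}. We find that $K*\dd A^n\to K*\dd A$ in
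$L^1$ and that $K*\dd M^n$ is tight. Hence $(Y^n,L^n)$ is tight.

\emph{Step 2: identification.} Let $(Y,L)$ be a limit in law along a subsequence. Then
$Y\ge0$ and $\E\|Y\|_1<\infty$. Independence of the increments of $L^n$ from the past
passes to the limit, so $L$ is a L\'evy process for the augmented filtration of
$(1*Y,L)$. Let $M=\int Y^{1/\alpha}\dd L$.

The elementary integral
$\Psi_j(y,\ell)=\int_0^\cdot(\Lambda_jy)^{1/\alpha}\dd\ell\in L^1$ is continuous at
almost every realization of $(Y,L)$. By (L1),
\[
\E\sup_t|\Psi_j(Y^n,L^n)_t-M^n_t|\le C\,\E\|\Lambda_jY^n-Y^n\|_1^{1/\alpha}.
\]
The right-hand side tends to $0$ as $j\to\infty$, uniformly in $n$, by tightness and the
bound on $\E\|Y^n\|_1$. The same holds for $(Y,L,M)$. Hence $(Y^n,L^n,M^n)$ converges in
law to $(Y,L,M)$ along the subsequence, with the last component taken in $L^1$.

Since $1*Y^n-K*(A^n+M^n)\to0$ in probability in $L^1$, we obtain $1*Y=K*(A+M)$. So
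$(Y,L)$ is a solution. By Proposition \ref{joint}, the whole sequence converges.
\end{proof}

The following construction is a variant of the splitting scheme in \cite{Alf,AS}.

\begin{prop}\label{exist}
Equation \eqref{eq} has a solution for every finite input $A$.
\end{prop}
\begin{proof}
We may assume that $A$ has no atom at $T$. Let $h=T/n$, $t_j=jh$,
$\kappa_j=K((j+1)h)$ and $a_j=A([t_j,t_{j+1}))$, and put $A^n=\sum_ja_j\delta_{t_j}$.
On $[t_j,t_{j+1})$ we define $Y^n$ recursively by
\[
Y^n_t=\sum_{i<j}\kappa_{j-i}\zeta_i
+\kappa_0\Big(a_j+\int_{t_j}^t(Y^n_{s-})^{1/\alpha}\dd L_s\Big),\qquad
\zeta_i=a_i+\int_{t_i}^{t_{i+1}}(Y^n_{s-})^{1/\alpha}\dd L_s .
\]
This is an ordinary stochastic equation of $\alpha$-root type. It has a nonnegative
strong solution whenever its initial value is nonnegative \cite{FL,YW}.

The sequence $(\kappa_j)$ is positive and log-convex. By Kaluza's theorem \cite{Kal},
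there are therefore $c_l\ge0$ with $\kappa_j=\sum_{l=1}^jc_l\kappa_{j-l}$ for $j\ge1$.
Consequently
\[
\sum_{i<j}\kappa_{j-i}\zeta_i=\sum_{l=1}^jc_l\,Y^n_{t_{j-l+1}-}\ge0 ,
\]
and the recursion is well defined. By (L1) the stochastic integrals are martingales, so
$\E Y^n\le K*\dd A^n$.

Moreover, $Y^n_t=\int_{[0,t]}K_n(t,s)\,\dd(A^n+M^n)_s$ for a kernel $K_n$ with
\[
K(t-s+2h)\le K_n(t,s)\le K(t-s).
\]
Since $K(\cdot+2h)\to K$ in $L^\alpha$, \eqref{conv} shows that Proposition \ref{limit}
applies to the left-continuous versions of the $Y^n$.
\end{proof}

\begin{prop}\label{ywc}
Equation \eqref{eq} has a strong solution if and only if pathwise uniqueness holds. In
that case every solution is strong.
\end{prop}
\begin{proof}
If $\Phi(L)$ is a solution, then by Proposition \ref{joint} every solution satisfies
$Y=\Phi(L)$. The converse is the argument of Yamada and Watanabe \cite{YW,Kurtz}. Let
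$(Y,L)$ be a solution, and let $Y'$ be a conditionally independent copy of $Y$ given
$L$. The conditional law of $Y\one_{[0,t]}$ given $L$ depends only on the path of $L$ up
to time $t$. Hence $L$ is a L\'evy process for the filtration generated by
$(1*Y,1*Y',L)$, and both $Y$ and $Y'$ are solutions. If $Y=Y'$ a.s., the conditional law
of $Y$ given $L$ is a point mass.
\end{proof}

\section{Behaviour of the process $Y$ near zero}

The two regimes are distinguished by the size of the solutions of \eqref{ric} for
singular $f$. The rough regime is described by the condition
\begin{equation}\label{rough}
K(t)\ge ct^{\beta-1}\ \text{ on }(0,T]\quad\text{for some }\beta\in(0,\alpha-1).
\end{equation}
We have $R(u)\int_0^uK\le(K*R)(u)=1$, and $\Pi(u)\le2R(u/2)/u$ by convexity. So
\eqref{rough} implies
\begin{equation}\label{Rbound}
R(u)\le Cu^{-\beta},\qquad \Pi(u)\le Cu^{-1-\beta},\qquad 0<u\le T .
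\end{equation}

\begin{lem}\label{upper}
Assume \eqref{rough} and let $0<\gamma<\alpha$. Then $\|\psi_f\|_1$ is bounded uniformly
over all bounded $f$ with $0\le f(u)\le u^{-\gamma}$.
\end{lem}
\begin{proof} See the appendix. \end{proof}

\begin{lem}\label{lower}
Assume \eqref{frac} with $\alpha-1\le\beta<1$. Let $\psi_{\lambda,n}$ be the solution of
\eqref{ric} for $f=\lambda n\one_{[0,1/n]}$. Then there are $c>0$ and $\lambda_0>1$ such
that
\[
\liminf_{n\to\infty}\,t^{-\beta}\int_0^t\psi_{\lambda,n}(u)\,\dd u
\ge c(\log\lambda)^{\alpha/(\alpha-1)},\qquad \lambda\ge\lambda_0,\quad 0<t\le T .
\]
\end{lem}
\begin{proof} See the appendix. \end{proof}

\subsection{The rough regime}\label{sub}
Let $Y$ solve \eqref{eq} for an input with density $A'$. Call $t\in(0,T)$ \emph{regular}
if $(R*Y)(t)=Z_t$ a.s. By Lemma \ref{mass} and Fubini's theorem, almost every $t$ is
regular. For regular $t$ and $0\le s\le T-t$, define
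\begin{align}
\rho^t_s&=A_{t+s}-A_t+\int_0^t\big(R(u)-R(u+s)\big)Y_{t-u}\,\dd u,\label{rho}\\
N^t_s&=M_{t+s}-M_t+\rho^t_s .\label{N}
\end{align}
The function $\rho^t$ is $\F_t$-measurable, absolutely continuous and nondecreasing. It
vanishes at $0$ and is bounded by the integrable variable $A_T+Z_t$. Subtracting the
identities $R*Y=Z$ at the times $t+s$ and $t$, we get
\begin{equation}\label{Npos}
N^t_s=\int_0^sR(s-u)Y_{t+u}\,\dd u\qquad\text{for a.e.\ }s,\ \text{a.s.}
\end{equation}
In particular $N^t\ge0$. So after time $t$ the process behaves as if it started afresh
from zero with input $\rho^t$. We next show that, with positive probability, this input
is weak at small times.

\begin{prop}\label{quiet}
Assume \eqref{rough} and let $0<r<1$. Then for almost every $t\in(0,T)$,
\[
\PP\Big(\int_0^{T-t}s^{-r}\,\dd\rho^t_s<\infty\Big)>0 .
\]
\end{prop}
\begin{proof}
Put $\gamma=r+\beta$, so that $\gamma<\alpha$. The density of $\rho^t$ is
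$A'(t+s)+\int_0^t\Pi(u+s)Y_{t-u}\dd u$. By \eqref{Rbound} and the identity
$\int_0^\infty s^{-r}(u+s)^{-1-\beta}\dd s=Cu^{-\gamma}$,
\[
\int_0^{T-t}s^{-r}\dd\rho^t_s\le\int_0^{T-t}s^{-r}A'(t+s)\,\dd s
+C\int_0^tu^{-\gamma}Y_{t-u}\,\dd u .
\]
The first term on the right is integrable in $t$, hence finite for a.e.\ $t$. For the
second, let $\psi_n$ solve \eqref{ric} with $f(u)=n\wedge u^{-\gamma}$. By \eqref{lap},
\[
\E\exp\Big\{-\int_0^tu^{-\gamma}Y_{t-u}\,\dd u\Big\}
=\exp\Big\{-\lim_{n\to\infty}(\psi_n*A')(t)\Big\}.
\]
Lemma \ref{upper} bounds $\|\psi_n*A'\|_1$ uniformly in $n$. By Fatou's lemma, the
right-hand side is therefore positive for a.e.\ $t$.
\end{proof}

\subsection{The complementary regime}

\begin{prop}\label{neg}
Assume \eqref{frac} with $\alpha-1\le\beta<1$. Then every solution satisfies
$\E\int_0^TY_t^{-q}\,\dd t<\infty$ for all $q>0$.
\end{prop}
\begin{proof}
For almost every $t$ we have $n\int_{t-1/n}^tY_s\,\dd s\to Y_t$ a.s. By \eqref{frac},
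$(\psi*\dd A)(t)\ge ct^{-\beta}\int_0^t\psi$ for every $\psi\ge0$. So for such $t$,
\eqref{lap} and Lemma \ref{lower} give
\[
\E e^{-\lambda Y_t}\le\exp\{-c(\log\lambda)^{\alpha/(\alpha-1)}\},\qquad
\lambda\ge\lambda_0 .
\]
The right-hand side does not depend on $t$ and decays faster than any power of
$\lambda$. Now use
$\E Y_t^{-q}=\Gamma(q)^{-1}\int_0^\infty\lambda^{q-1}\E e^{-\lambda Y_t}\dd\lambda$.
\end{proof}

\section{Non-existence of strong solutions}

In this section we assume \eqref{rough}. We fix an exponent $p$ and define $r$ by
\[
\frac{\beta}{\alpha-1}<p<1,\qquad r=\frac{p+\beta}{\alpha}.
\]
Then $0<r<p<1$.

A \emph{cluster} is a solution of \eqref{eq} with input $\varepsilon\delta_t$, where
$\varepsilon\ge0$ and $t<T$. By Lemma \ref{mass} it vanishes before time $t$, and
$(Z_{t+s})_{s\ge0}$ is a nonnegative martingale started at $\varepsilon$. We define its
\emph{lifetime} by
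\[
\tau=\inf\{s\in[0,T-t]:Z_{t+s}\le s^p\},\qquad\inf\emptyset=\infty .
\]

\begin{lem}\label{cluster}
There are constants $C_1,C_2$, independent of $\varepsilon$, of $t$ and of the
filtration, such that for $0<s\le T-t$,
\begin{align}
\PP(\tau>s\mid\F_t)&\le C_1\varepsilon s^{-r},\label{c1}\\
\E[Z_{t+s}\one_{\{\tau>s\}}\mid\F_t]&\ge\varepsilon(1-C_2s^{p-r}).\label{c2}
\end{align}
\end{lem}
\begin{proof}
Let $\lambda>0$. By (L2), $\exp\{-\lambda Z_{t+s}-\lambda^\alpha S_{t+s}/\alpha\}$ is a
local martingale in $s$. It is bounded by $1$, because $Z\ge0$. Hence
\[
\E[e^{-\lambda^\alpha S_{t+s}/\alpha}\mid\F_t]\ge e^{-\lambda\varepsilon}
\ge1-\lambda\varepsilon .
\]
With $\lambda=x^{-1/\alpha}$ this gives
$\PP(S_{t+s}\ge x\mid\F_t)\le C\varepsilon x^{-1/\alpha}$ for all $x>0$. On the other
hand, on $\{\tau>s\}$ we have
\[
S_{t+s}=\int_0^sK(s-v)Z_{t+v}\,\dd v\ge c\int_0^s(s-v)^{\beta-1}v^p\,\dd v
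\ge cs^{p+\beta}.
\]
This proves \eqref{c1}.

By right-continuity, $Z_{t+\tau}\le\tau^p$ on $\{\tau\le s\}$. Optional stopping and
\eqref{c1} now yield
\[
\varepsilon-\E[Z_{t+s}\one_{\{\tau>s\}}\mid\F_t]
\le\E[\tau^p\one_{\{\tau\le s\}}\mid\F_t]
\le\int_0^spv^{p-1}C_1\varepsilon v^{-r}\,\dd v ,
\]
which is \eqref{c2}.
\end{proof}

\begin{thm}\label{nostrong}
Let $\alpha\in(1,2]$, and let $K\in L^\alpha$ be completely monotone and satisfy
\eqref{rough}. Let the input $A$ be absolutely continuous with $A_T>0$. Then \eqref{eq}
has no strong solution on $[0,T]$, and pathwise uniqueness fails.
\end{thm}
\begin{proof}
By Proposition \ref{ywc} it suffices to prove the first assertion. Suppose that
$\Phi(L)$ is a solution.

\medskip
\emph{Step 1: choice of a time scale.} Let $\rho^t$ be defined by \eqref{rho} for this
solution. For $\delta>0$, put
\[
\varphi(t)=\PP\Big(C_1\int_0^\delta s^{-r}\dd\rho^t_s\le\frac14\Big)
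\]
if $t<T-\delta$ is regular, and $\varphi(t)=0$ otherwise. By Proposition \ref{quiet},
$\varphi(t)$ has a positive limit as $\delta\downarrow0$, for a.e.\ $t$. We can
therefore fix $\delta$ so small that
\begin{equation}\label{delta}
C_2\delta^{p-r}\le\frac14\qquad\text{and}\qquad c_0:=\int_0^T\varphi\,\dd A>0 .
\end{equation}

\medskip
\emph{Step 2: lumping the input.} For $n\ge1$ and $1\le k\le n$, let
$I_k=[(k-1)T/n,kT/n)$ and $\varepsilon_k=A(I_k)$. Choose $t_k\in I_k$ such that
\begin{equation}\label{tk}
\varepsilon_k\varphi(t_k)\ge\int_{I_k}\varphi\,\dd A .
\end{equation}
The measures $A^n=\sum_k\varepsilon_k\delta_{t_k}$ converge weakly to $A$.

By Proposition \ref{exist}, a product space carries independent clusters $(Y^k,L^k)$
with inputs $\varepsilon_k\delta_{t_k}$, together with a further independent copy $L^0$
of $L$. We use the augmented product filtration, and write $Z^k$ and $\tau_k$ for the
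mass and the lifetime of the $k$th cluster. Put
\[
Y^{(n)}=\sum_{k=1}^nY^k,\qquad
L^{(n)}=\int\one_{\{Y^{(n)}=0\}}\dd L^0
+\sum_{k=1}^n\int\one_{\{Y^{(n)}>0\}}\Big(\frac{Y^k}{Y^{(n)}}\Big)^{1/\alpha}\dd L^k .
\]
By (L3), $L^{(n)}$ is a L\'evy process with the law of $L$. Also
$(Y^{(n)})^{1/\alpha}\dd L^{(n)}=\sum_k(Y^k)^{1/\alpha}\dd L^k$. Hence
$(Y^{(n)},L^{(n)})$ solves \eqref{eq} with input $A^n$.

On the same filtered space, $\tilde Y=\Phi(L^{(n)})$ solves \eqref{eq} with input $A$.
We claim that
\begin{equation}\label{dn}
d_n:=\|Y^{(n)}-\tilde Y\|_1\to0\qquad\text{in probability}.
\end{equation}
Indeed, Lemma \ref{mass} and Propositions \ref{joint} and \ref{limit} show that
$(Y^{(n)},L^{(n)})$ converges in law to $(\Phi(L),L)$. Given $\eta>0$, choose a
continuous map $\Phi':\mathbb D\to L^1$ with
$\PP(\|\Phi(L)-\Phi'(L)\|_1\ge\eta)\le\eta$. The portmanteau theorem gives
\[
\limsup_n\PP\big(\|Y^{(n)}-\Phi'(L^{(n)})\|_1\ge\eta\big)\le\eta .
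\]
Since every $L^{(n)}$ has the law of $L$, it follows that
$\limsup_n\PP(d_n\ge2\eta)\le2\eta$. This proves \eqref{dn}.

\medskip
\emph{Step 3: $\tilde Y$ does not follow a surviving cluster.} Fix $k$ with
$\varphi(t_k)>0$, and write $t=t_k$. Let $\tilde\rho$ and $\tilde N$ be the processes
\eqref{rho} and \eqref{N} of the solution $\tilde Y$ at time $t$. The event
\[
G_k=\Big\{C_1\int_0^\delta v^{-r}\dd\tilde\rho_v\le\frac14\Big\}
\]
belongs to $\F_t$ and has probability $\varphi(t_k)$.

Let $0<s\le\delta$. The process $\tilde N$ is nonnegative, $\tilde N-\tilde\rho$ is a
martingale started at $0$, and $\tilde\rho$ is $\F_t$-measurable. So optional stopping
and \eqref{c1} give, on $G_k$,
\begin{align*}
\E[\tilde N_s\one_{\{\tau_k>s\}}\mid\F_t]
&\le\E[\tilde N_{s\wedge\tau_k}\mid\F_t]=\E[\tilde\rho_{s\wedge\tau_k}\mid\F_t]\\
&=\int_0^s\PP(\tau_k>v\mid\F_t)\,\dd\tilde\rho_v\le\frac{\varepsilon_k}4 .
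\end{align*}
Together with \eqref{c2} and \eqref{delta}, this yields
\begin{equation}\label{gap}
\E\big[Z^k_{t+s}-\tilde N_s;\ \{\tau_k>s\}\cap G_k\big]
\ge\tfrac12\varepsilon_k\varphi(t_k).
\end{equation}

On the other hand, $Y^k$ vanishes before $t$ and $Y^k\le Y^{(n)}$. By Lemma \ref{mass}
and \eqref{Npos}, for a.e.\ $s$,
\[
Z^k_{t+s}-\tilde N_s=\int_0^sR(s-u)(Y^k-\tilde Y)_{t+u}\,\dd u
\le\int_0^sR(s-u)\,|Y^{(n)}-\tilde Y|_{t+u}\,\dd u .
\]
The integral of the right-hand side over $s\in[0,\delta]$ is at most $\|R\|_1d_n$.
Integrating \eqref{gap} over $s\in[\delta/2,\delta]$, we therefore obtain
\begin{equation}\label{gap2}
\tfrac14\delta\,\varepsilon_k\varphi(t_k)\le\|R\|_1\,\E[d_n;\ \tau_k>\delta/2].
\end{equation}

\medskip
\emph{Step 4: summation over the clusters.} Let $\nu_n$ be the number of indices $k$
with $\varphi(t_k)>0$ and $\tau_k>\delta/2$. Summing \eqref{gap2} and using \eqref{tk},
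we get
\begin{equation}\label{contra}
\tfrac14\delta c_0\le\|R\|_1\,\E[d_n\nu_n]\qquad\text{for all }n .
\end{equation}
The variable $\nu_n$ is a sum of independent indicators. By \eqref{c1}, its mean is at
most $C_1A_T(\delta/2)^{-r}$. So all its moments are bounded uniformly in $n$. By Lemma
\ref{mass}, $d_n$ is bounded in $L^q(\PP)$ for $q<\alpha$. Hence $d_n\nu_n$ is uniformly
integrable, and it tends to $0$ in probability by \eqref{dn}. This contradicts
\eqref{contra}.
\end{proof}

\section{Strong solutions for $(Y,X)$}

We return to the two-factor model. A solution of \eqref{model} is called strong if
$(Y,X)$ is a measurable function of $(L,B)$.

\begin{thm}\label{main}
Let the parameters satisfy \eqref{param}, and let $T>0$. Then \eqref{model} has a weak
solution on $[0,T]$, and the law of $(Y,X,L,B)$ is unique. Moreover, the following
statements are equivalent:
\begin{enumerate}
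\item[(a)] \eqref{model} has a strong solution on $[0,T]$;
\item[(b)] pathwise uniqueness holds for \eqref{model} on $[0,T]$;
\item[(c)] $\beta\ge\alpha-1$.
\end{enumerate}
\end{thm}
\begin{proof}
The second equation in \eqref{model} is linear and has the unique solution
\begin{equation}\label{X}
X_t=e^{-\theta t}x_0+m\int_0^te^{-\theta(t-s)}\dd s
+\int_0^te^{-\theta(t-s)}\sqrt{Y_s}\,\dd B_s .
\end{equation}
For $\beta=1$, statement (c) is true, and (a) and (b) hold by \cite{FL,YW}. So let
$\beta<1$, and write the first equation as \eqref{eq} with the data \eqref{red}.

Weak existence and uniqueness in law follow from Propositions \ref{exist} and
\ref{joint}. By Proposition \ref{joint}, $B$ is independent of $(Y,L)$. Thus $Y$ is a
function of $(L,B)$ only if it is a function of $L$. It follows that (a) and (b) are
equivalent to the corresponding statements for \eqref{eq}. By Proposition \ref{ywc} they
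are equivalent to each other. If $\beta<\alpha-1$, both fail by \eqref{frac} and Theorem
\ref{nostrong}.

It remains to prove pathwise uniqueness for \eqref{eq} when $\alpha-1\le\beta<1$. In
this case $\alpha<2$. Since $\alpha(1-\beta)<1$, we can choose $q\in(\alpha,2]$ with
$K\in L^q$. Define $q_*$ by $1/q+1/q_*=1/\alpha$.

Let $Y$ and $\tilde Y$ be two solutions driven by the same $L$, and put $D=Y-\tilde Y$.
Lemmas \ref{Lq} and \ref{mass} show that $\E\|D\|_q<\infty$. By Proposition \ref{neg},
$H=Y^{1/\alpha-1}$ satisfies $\|H\|_{q_*}<\infty$ a.s. Since $|1-v^{1/\alpha}|\le|1-v|$
for $v\ge0$, we have
\[
|Y^{1/\alpha}-\tilde Y^{1/\alpha}|\le H|D| .
\]
For $\eta>0$, define the stopping times
\[
\tau=T\wedge\inf\Big\{t:\int_0^t|D_s|\,\dd s>0\Big\},\qquad
\tau'=T\wedge\inf\Big\{t\ge\tau:\int_\tau^tH_s^{q_*}\dd s\ge\eta^{q_*}\Big\}.
\]
On $[0,\tau']$ we have
$D=K*\big(\one_{[0,\tau']}(Y^{1/\alpha}-\tilde Y^{1/\alpha})\dd L\big)$, and $D$
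vanishes on $[0,\tau]$. So Lemma \ref{Lq} and H\"older's inequality give
\[
\E\|D\one_{[0,\tau']}\|_q\le C\|K\|_q\,\E\|HD\one_{(\tau,\tau']}\|_\alpha
\le C\|K\|_q\,\eta\,\E\|D\one_{[0,\tau']}\|_q .
\]
For small $\eta$ this forces $D=0$ on $[0,\tau']$, and hence $\tau'=\tau$. But
$\tau'>\tau$ on $\{\tau<T\}$, because $\|H\|_{q_*}<\infty$. Therefore $\tau=T$ a.s.
\end{proof}

In the rough regime, even single random variables of the model fail to be determined by
the noise.

\begin{cor}\label{cor}
Assume \eqref{param} with $\beta<\alpha-1$, and let $t>0$. Then neither
$\int_0^tY_s\,\dd s$ nor $X_t$ is a.s.\ equal to a function of $(L,B)$. For $\alpha=2$
and $\varrho\in[-1,1]$, the same is true of the rough Heston log-price
\[
P_t=-\frac12\int_0^tY_s\,\dd s
+\int_0^t\sqrt{Y_s}\,\big(\varrho\,\dd L_s+\sqrt{1-\varrho^2}\,\dd B_s\big).
\]
In particular, no sequence of functions of $(L,B)$ converges in probability to any of
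these variables.
\end{cor}
\begin{proof}
Suppose that one of these variables, say $\xi$, is a function of $(L,B)$. Then the
martingale $U_v=\E[\xi\mid\F_v]$ is adapted to the completed filtration of $(L,B)$. Put
$k=1*K$, which is strictly increasing.

If $\xi=S_t$, then $\dd U_v=k(t-v)\,\dd M_v$. So $U$ determines $M$, and hence $S=K*Z$,
on $[0,t)$. If $\xi=X_t$, then $\dd[U]_v=e^{-2\theta(t-v)}Y_v\,\dd v$ by \eqref{X}. If
$\xi=P_t$, then
\[
\dd[U]_v=\big((\varrho-\tfrac12k(t-v))^2+1-\varrho^2\big)Y_v\,\dd v ,
\]
and the weight is positive for a.e.\ $v$. In each case $Y\one_{[0,t]}$ is a function of
$(L,B)$. This contradicts Theorem \ref{main} with $T=t$.
\end{proof}

\begin{rem}
For $\alpha=2$, the weak solution constructed in \cite{ALP} has continuous paths. By
uniqueness in law, every solution in our sense has a continuous version. So pathwise
uniqueness for the rough Heston model fails in the usual class of continuous nonnegative
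solutions.
\end{rem}

\begin{rem}
Theorem \ref{nostrong} also applies to \eqref{model} with $y_0=0$ and $a>0$. The
assumption $y_0>0$ is needed only in our proof of pathwise uniqueness, and we make no
claim for $y_0=0$ and $\alpha-1\le\beta<1$. For $\alpha=2$, Theorem \ref{nostrong}
covers every completely monotone kernel in $L^2$ that blows up at least like a power at
zero. Weaker singularities are not covered.
\end{rem}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{Lq}]
We may assume that $\|k\|_q=1$. Put $V=\|H\|_\alpha$ and fix $x>0$. Let $H^x$ be the
process $H$ set to zero after the time at which $\int_0^\cdot|H|^\alpha$ reaches
$x^\alpha$. Then $\|H^x\|_\alpha=V\wedge x$, and $H^x=H$ a.e.\ on $\{V\le x\}$. We split
$H^x\dd L$ into three parts, according to the size $|H^x_s|z$ of its jumps.

Jumps larger than $x$ occur with probability at most
\[
\E\int_0^T\nu\big(\{z:|H_s^x|z>x\}\big)\dd s=Cx^{-\alpha}\E(V\wedge x)^\alpha .
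\]
The compensator of these jumps has a density of modulus $Cx^{1-\alpha}|H^x_s|^\alpha$.
By Young's inequality, its convolution with $k$ has $L^q$-norm at most
$Cx^{1-\alpha}(V\wedge x)^\alpha$. Finally, let $W$ be the convolution of $k$ with the
compensated small jumps. The Burkholder--Davis--Gundy inequality, applied for each $t$,
and $q\le2$ give
\[
\E\|W\|_q^q\le C\,\E\int_0^T\!\!\int_{\{|H^x_s|z\le x\}}|H^x_sz|^q\,\nu(\dd z)\,\dd s
\le Cx^{q-\alpha}\E(V\wedge x)^\alpha .
\]
By Markov's inequality we conclude that
\[
\PP\big(\|k*(H\,\dd L)\|_q>2x\big)\le\PP(V>x)+Cx^{-\alpha}\E(V\wedge x)^\alpha .
\]
Now integrate over $x>0$ and use
$\int_0^\infty x^{-\alpha}(V\wedge x)^\alpha\dd x=\alpha V/(\alpha-1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{upper}]
Write $\psi=\psi_f$ and $J=\|\psi\|_1<\infty$. Convolving \eqref{ric} with $R$ gives
\begin{equation}\tag{A.1}\label{A1}
(R*\psi)(v)+\frac1\alpha\int_0^v\psi^\alpha=\int_0^vf,\qquad 0\le v\le T .
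\end{equation}
Let $2s\le T$ and $v\in[s/2,s]$. Subtracting \eqref{A1} at $v$ from \eqref{A1} at $2s$,
we get
\[
\frac1\alpha\int_s^{2s}\psi^\alpha\le\int_{s/2}^{2s}f+(R*\psi)(v).
\]
We average over $v$ and use $\int_0^sR*\psi\le J\int_0^sR\le CJs^{1-\beta}$, which
follows from \eqref{Rbound}. The result is
$\int_s^{2s}\psi^\alpha\le C(s^{1-\gamma}+Js^{-\beta})$. By H\"older's inequality,
\[
\int_s^{2s}\psi\le C\big(s^{1-\gamma/\alpha}+J^{1/\alpha}s^{(\alpha-1-\beta)/\alpha}\big).
\]
Both exponents of $s$ are positive. Summing over $s=2^{-j}T$, $j\ge1$, gives
$J\le C(1+J^{1/\alpha})$ with $C$ independent of $f$. Since $\alpha>1$, this bounds $J$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
Put $k=1*K$, so that $cw^\beta\le k(w)\le Cw^\beta$ on $[0,T]$.

\emph{Step 1: constant $f$.} Let $f\equiv\phi>0$. We claim that
\begin{equation}\tag{A.2}\label{A2}
\psi_\phi(w)\ge c\min(\phi w^\beta,\phi^{1/\alpha}),\qquad 0\le w\le T .
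\end{equation}
From $\psi_\phi\le\phi k$ and \eqref{ric} we get
$\psi_\phi\ge\phi k-\phi^\alpha k^{\alpha+1}$. Hence $\psi_\phi(w)\ge\phi k(w)/2$ as
long as $\phi^{\alpha-1}k(w)^\alpha\le1/2$. At the point where equality holds in this
condition, the lower bound equals $c\phi^{1/\alpha}$. Moreover, $\psi_\phi$ is
nondecreasing, as one sees by applying Lemma \ref{riclem} to $\phi\one_{[h,T]}\le\phi$.
This proves \eqref{A2}.

\emph{Step 2: a doubling inequality.} Let $\psi=\psi_f$ for a bounded $f\ge0$. Put
$I(s)=\int_0^s\psi$ and fix $s\le T/2$. Subtracting \eqref{A1} at $s$ from \eqref{A1} at
$s+w$ shows that $\hat\psi(w)=\psi(s+w)$, $0\le w\le s$, satisfies \eqref{A1} with $f$
replaced by the integrable function
\[
\hat f(w)=f(s+w)+\int_0^s\Pi(u+w)\psi(s-u)\,\dd u\ \ge\ cs^{-1-\beta}I(s).
\]
Hence $\hat\psi$ solves \eqref{ric} with $\hat f$ on $[0,s]$. By Lemma \ref{riclem} and
\eqref{A2},
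\begin{equation}\tag{A.3}\label{A3}
\begin{split}
I(2s)-I(s)&\ge c\min\big(I(s),\,s^{1-(1+\beta)/\alpha}I(s)^{1/\alpha}\big)\\
&\ge c\min\big(I(s),\,I(s)^{1/\alpha}\big).
\end{split}
\end{equation}
The last step uses $1+\beta\ge\alpha$. The constant does not depend on $f$. So
\eqref{A3} also holds for the nondecreasing function
$I_\lambda(s)=\liminf_n\int_0^s\psi_{\lambda,n}$, which is finite because
$\psi_{\lambda,n}\le K*f$.

\emph{Step 3: small times.} Let $f=\lambda n\one_{[0,1/n]}$. From
$\psi_{\lambda,n}\le K*f$ and Young's inequality we obtain
\[
\int_0^t\psi_{\lambda,n}\ge(k*f)(t)-k(t)\,\lambda^\alpha\int_0^tK^\alpha .
\]
Here $(k*f)(t)\to\lambda k(t)$ as $n\to\infty$, and $\int_0^tK^\alpha\le Ct^\mu$ with
$\mu=\alpha\beta-\alpha+1>0$. Put $u_\lambda=c_1\lambda^{-(\alpha-1)/\mu}$ with a small
constant $c_1>0$. Take $\lambda\ge\lambda_0>1$, with $\lambda_0$ so large that
$u_\lambda<1\wedge T^2$. Then
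\[
I_\lambda(t)\ge c\lambda t^\beta\quad\text{for }t\le u_\lambda,\qquad
I_\lambda(u_\lambda)\ge c\lambda^{(\beta-\alpha+1)/\mu}\ge c .
\]

\emph{Step 4: conclusion.} Put $x_j=I_\lambda(2^ju_\lambda)$ as long as
$2^ju_\lambda\le T$. By \eqref{A3} and $x_0\ge c$, we have
$x_{j+1}\ge x_j+cx_j^{1/\alpha}$. Thus $x_j^{1-1/\alpha}$ increases by at least a
positive constant at each step, and $x_j\ge cj^{\alpha/(\alpha-1)}$.

There are now three cases. If $t\le u_\lambda$, then
$t^{-\beta}I_\lambda(t)\ge c\lambda$. If $u_\lambda\le t\le u_\lambda^{1/2}$, then
$t^{-\beta}I_\lambda(t)\ge cu_\lambda^{-\beta/2}$, which is a constant times a positive
power of $\lambda$. If $u_\lambda^{1/2}\le t\le T$, then, after increasing $\lambda_0$,
we have $I_\lambda(t)\ge x_j$ for some $j\ge c\log\lambda$. In each case the asserted
bound follows.
\end{proof}

\end{document}
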